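# Stationary isothermic surfaces in Euclidean spaces of every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be open, with $N=n+1\ge2$. Put $K=\mathbb R^N\setminus\Omega$, $f=\chi_K$ and $u(\cdot,t)=G_t*f$, where $G_t$ is the heat kernel. A hypersurface $\Gamma$ is *stationary isothermic* if
$$u(z,t)=a(t)\qquad(z\in\Gamma,\ t>0)$$
for some function $a$. Equivalently, $|\Omega\cap B(z,r)|$ is independent of $z\in\Gamma$ for every $r$ [MPS]. If the latter holds on $\partial\Omega$ for all $r$ below some $r_0>0$, then $\Omega$ is called *uniformly dense*.

Magnanini, Prajapat and Sakaguchi [MPS] asked for a classification of the domains having a stationary isothermic surface. The problem is studied in two settings.

**(I)** $\Gamma=\partial\Omega\neq\emptyset$, and $\Omega$ is locally the epigraph of a continuous function.

**(II)** $\Omega$ is a domain with connected boundary $\partial\Omega=\partial(\mathbb R^N\setminus\overline\Omega)$. There is a domain $D$ with $\overline D\subset\Omega$ such that $\Gamma$ is a component of $\partial D$, $\operatorname{dist}(\Gamma,\partial\Omega)=\operatorname{dist}(\partial D,\partial\Omega)$, and $D$ satisfies the interior cone condition on $\Gamma$.

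**Previous results.**

- A bounded connected boundary is a sphere (see [MPS] and the introduction of [MPeS]).
- Magnanini, Peralta-Salas and Sakaguchi [MPeS] solved (II) for $N=3$, leaving higher dimensions open.
- In (I) with $N=3$, a connected boundary is a sphere, a circular cylinder or a minimal surface [MPS]. The minimal case was treated assuming finite total curvature [MPS] or finite topology [MPeS, §5].
- If $N=3$ and $a\equiv\frac12$, Nitsche [N] showed that a connected boundary is a plane or a helicoid. Bisterzo and Savo [BS] extended this to three-dimensional space forms.
- For unbounded boundaries with $N\ge4$, the results known to me require global hypotheses, such as being an entire graph with further restrictions [S1, S2].

**New results.** A *round cylinder* is a hypersurface congruent to $S^l(r)\times\mathbb R^{n-l}$ with $1\le l\le n$. This includes spheres.

**Theorem A.** *Let $N\ge2$, and let $\Gamma$ be stationary isothermic in setting (I) or (II). In setting (I), assume $a\not\equiv\frac12$. Then $\partial\Omega$ is a round cylinder or a union of parallel hyperplanes.*

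Nothing is assumed about curvature, topology or behaviour at infinity. The helicoid shows that the hypothesis $a\not\equiv\frac12$ is necessary.

**Theorem B.** *Let $M$ be a connected minimal surface that is relatively open in the boundary of $\Omega\subset\mathbb R^3$, with $\Omega$ on one side. Suppose that $|\Omega\cap B(y,r)|$ is independent of $y\in M$ for each small $r$. Then $M$ is part of a plane or a helicoid.*

**Corollary C.** *In $\mathbb R^3$, the connected stationary isothermic boundaries are exactly the planes, spheres, circular cylinders and helicoids. The same list describes the smooth connected boundaries of uniformly dense domains.*

This settles the problem in setting (II) in every dimension, and in setting (I) for connected boundaries in $\mathbb R^3$. I do not classify the boundaries with $a\equiv\frac12$ for $N\ge4$, which is the higher-dimensional version of the problem Nitsche solved.

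**Method.** As in Sakaguchi [S2], we rescale the temperature parabolically at short times and read the geometry from the first correction to the limit. This gives known curvature equations. We also use expansions at large times (§3), and to fifth order (§6).

Obtaining polynomials from large-time Gaussian expansions is an idea from [KoP, KiP]. Lemma 6 is a version of the self-mirror principle of [AQ]. Lemma 11 uses the Gauss parametrization [DG], and §6 uses a rank argument in the manner of [C].

## 2. Preliminaries

### The short-time blow-up

Let $M=\partial\Omega$.

In setting (I), write $K=\{x_N\le\varphi(x')\}$ near $0\in M$. Then
$$\partial_Nu(0,t)=-\int_{|x'|<\delta}G_t(x',\varphi(x'))\,dx'+O(e^{-\delta'/t}).$$
For each $\varepsilon>0$, the integral exceeds $e^{-\varepsilon/t}$ when $t$ is small. So $M$ is real analytic, by the implicit function theorem. We put $R=0$ in this setting.

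In setting (II), [MPeS, Lemma 2.1], which holds for all $N$, gives the following. Both $M$ and $\Gamma$ are embedded analytic hypersurfaces. Every point of $\Gamma$ has the same distance $R>0$ from $M$. The map $y\mapsto y+R\nu(y)$ is a diffeomorphism $M\to\Gamma$, and $\kappa_i<1/R$.

Here $\nu$ points into $\Omega$, and the $\kappa_i$ are the eigenvalues of $-d\nu$. Put $J_y(s)=\prod(1-s\kappa_i(y))$. We orient $\Gamma$ by the same $\nu$, so its curvatures are $k_i=\kappa_i/(1-R\kappa_i)$.

Take $y=0$, $\nu=e_N$ and $\varphi=\frac12\sum\kappa_ix_i^2+O(|x'|^3)$. Substituting $x'=\sqrt t\,\xi$ in the integral for $u(y+R\nu,t)$ gives, as $t\to0$,
$$a(t)=\frac12+\frac{\sqrt t}{2\sqrt\pi}\sum\kappa_i+o(\sqrt t)\quad(R=0),\qquad 
a(t)\sim\frac{\sqrt t\,e^{-R^2/4t}}{R\sqrt{\pi J_y(R)}}\quad(R>0).\tag{1}$$
Hence there is a constant $H$, or a constant $c>0$, such that
$$\sum k_i=H\quad(R=0),\qquad \prod(1-R\kappa_i)=c,\quad\prod(1+Rk_i)=1/c\quad(R>0).\tag{2}$$
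All the factors are positive. Each equation can be written as $E=\text{const}$, with $E$ strictly increasing in each curvature. We say that (2) has *flat type* if $H=0$, respectively $c=1$.

By (1), $a$ is nonconstant under the hypotheses of Theorem A. We assume these hypotheses through §5. Limits of closed sets are taken in the local Hausdorff sense.

### Three lemmas

We have $|D^lu(\cdot,t)|\le C_lt^{-l/2}$ everywhere, and $\Delta u=a'$ on $\Gamma$.

**Lemma 1.** *Let $0\in\Gamma$ and $d\ge2$. Let $T_j$ be the Taylor polynomial of degree $d$ at $0$ of $u(\cdot,t_j)-a(t_j)$. Suppose $\sup|D^{d+1}u(\cdot,t_j)|=o(|a'(t_j)|)$. Then every subsequential limit $P$ of $T_j/\|T_j\|$ vanishes on $\Gamma$, and $\Delta P=\lim a'(t_j)/\|T_j\|$ on $\Gamma$.*

*Proof.* Since $\Delta T_j(0)=a'(t_j)$, we have $\|T_j\|\gtrsim|a'(t_j)|$. So $(u(\cdot,t_j)-a(t_j))/\|T_j\|\to P$ in $C^2_{\rm loc}$. ∎

A *quadric* is the zero set of a nonzero polynomial of degree at most two.

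**Lemma 2.** *A complete connected immersed analytic hypersurface that lies in a quadric, and whose curvatures $k_i$ satisfy (2), is a hyperplane or a round cylinder. In flat type it is a hyperplane.*

*Proof.* Suppose it is not a hyperplane. Split off the Euclidean factor of the quadric, leaving $Q=\{P=0\}\subset\mathbb R^q$ with $q\ge2$. Put $A=D^2P$.

The factor $Q$ is not a cone, since the curvature would blow up along a segment of finite length. So $Q$ is smooth with nondegenerate second fundamental form, and (2) holds on a component of $Q$.

If $Q$ is a nonround ellipsoid, its curvatures at the end of the longest axis are termwise larger in absolute value than at the end of the shortest axis. This contradicts (2).

If $Q$ is unbounded, then $|\nabla P|\to\infty$ and $k\to0$ along some sequence, so (2) has flat type. For $R=0$ this gives $\nu\cdot A\nu=\operatorname{tr}A$ on an open set of unit vectors. Hence $A=0$, a contradiction.

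For $R>0$, the form $k$ must be indefinite, so $Q$ contains a line $x+sv$. Nondegeneracy gives $Av\ne0$. On this line, $g^2=|\nabla P|^2$ is a quadratic in $s$ without real roots, so $g$ is not rational. We have
$$\prod(1\pm Rk_i)=E_0(s)\pm E_1(s)/g$$
with $E_0,E_1$ rational. So (2) forces $E_1=0$, and then $\prod(1-R^2k_i^2)=1$. Since $k\to0$ along the line, $k=0$ for large $s$, a contradiction.

Finally, round cylinders are not of flat type. ∎

**Lemma 3.** *Let closed sets $F_j$ converge to $F$. Suppose that, in a given open set, their boundaries are smooth and satisfy one of the equations (2) for the outer normal. Suppose that there $F$ lies on the inner side of a smooth solution $T$ of the same equation. Then $F\cap T$ is open in $T$.*

*Proof.* Write $T$ locally as the graph of $\varphi$, with $F$ below it. If the contact set is not open, some closed ball $\overline B(x_0,\rho)\subset\mathbb R^n$ meets its projection in exactly one point $x_1$, which lies on the boundary sphere. Put $\psi=e^{-\lambda|x-x_0|^2}-e^{-\lambda\rho^2}$.

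Take a small ball $B'$ about $x_1$, then $\lambda$ large, then $\varepsilon$ small. The graph of $\varphi-\varepsilon\psi$ has strictly smaller $E$ than $T$ over $B'$. It lies strictly above $F$ over $\partial B'$ and meets $F$ over $x_1$. For large $j$, a vertical translate of it touches $F_j$ from above at an interior point. This contradicts the monotonicity of $E$. ∎

## 3. When $\Gamma$ misses arbitrarily large balls

**Proposition 4.** *If $\sup_x\operatorname{dist}(x,\Gamma)=\infty$, then either $\Gamma$ lies in a quadric or*
$$a(t)=\int_R^\infty(4\pi t)^{-1/2}e^{-s^2/4t}\,ds.\tag{3}$$

*Proof.* Take balls of radii $L_j\to\infty$ that miss $\Gamma$ and touch it at points $z_j$. After passing to a subsequence, choose $F\in\{f,1-f\}$ so that $\alpha_j=(G_{L_j^2}*F)|_\Gamma\le\frac12$.

Every closed ball $B$ of radius $L_j$ satisfies $\int_BF\le C\alpha_jL_j^N$. If $B$ meets $M$, this holds because $B\subset B(z,3L_j)$ for some $z\in\Gamma$. Otherwise, translate $B$ until it first meets $M$; the integral does not change.

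Thus $F_j=F(z_j+L_j\,\cdot)/\alpha_j$ has uniformly bounded mass on unit balls. Along a subsequence,
$$F_j\rightharpoonup\mu,\qquad v_j=G_\tau*F_j\to v=G_\tau*\mu\ \text{ in }C^\infty_{\rm loc},\qquad(\Gamma-z_j)/L_j\to Z.$$
The set $Z$ contains $0$ and misses an open ball with $0$ on its boundary. On $Z$ we have $v(\cdot,\tau)=v(0,\tau)$, and $v(0,1)=1$.

Suppose $\partial_\tau v(0,\tau)\neq0$ for some $\tau$. Then $|a'(\tau L_j^2)|\gtrsim\alpha_jL_j^{-2}$, while $\sup|D^3u(\cdot,\tau L_j^2)|\lesssim\alpha_jL_j^{-3}$. By Lemma 1, $\Gamma$ lies in a quadric.

Otherwise $v=1$ on $Z\times(0,\infty)$. Off $Z$, the $F_j$ are eventually locally constant, with value $0$ or $1/\alpha_j\ge2$. So $\mu$ is not Lebesgue measure, and $v(\cdot,1)\not\equiv1$. By analyticity, $|Z|=0$. Also $\mu(B(z,r))\le Cr^N$ for $z\in Z$, so $\mu(Z)=0$.

If $\alpha_j\to0$, the mass bound gives $\mu=0$ off $Z$. Then $\mu=0$, which is absurd. So we may assume $\alpha_j\to\alpha>0$, and $\mu$ has bounded density.

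On each component of $\mathbb R^N\setminus Z$, the bounded caloric function $v-1$ has zero lateral values and a nonzero constant initial value. It therefore has a strict sign there. (To handle the corner at $\tau=0$, compare with $G_\tau*\chi_{Z_\varepsilon}$, where $Z_\varepsilon$ is the $\varepsilon$-neighbourhood of $Z$, and let $\varepsilon\to0$.) Hopf's lemma gives $\nabla v(0,1)\ne0$.

Near $0$, the sets $\{v_j(\cdot,1)=1\}$ are thus connected graphs converging in $C^2$. The hypersurface $(\Gamma-z_j)/L_j$ is open and closed in this graph, so it coincides with it there. Hence $K-z_j$ converges to a half-space at distance $R$ from $0$. This gives (3). ∎

For $R=0$, (3) says $a\equiv\frac12$, which is excluded. For $R>0$ we use the first correction to the large-time limit.

**Proposition 5.** *If $R>0$ and (3) holds, then $\Gamma$ lies in a quadric.*

*Proof.* Suppose not, and let $0\in\Gamma$. By (1), $c=1$.

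*Step 1: $\Gamma$ lies in an irreducible cubic.* Since $a'(t)\asymp t^{-3/2}$ as $t\to\infty$, Lemma 1 applies with $d=3$ to any sequence $t_j\to\infty$. Every limit $P$ has degree exactly three. Consequently
$$|D^3u(0,t)|\asymp t^{-3/2}\qquad(t\to\infty),\tag{4}$$
and $\Delta P$ equals a constant $\beta\neq0$ on $\Gamma$. Since $\Delta P$ is affine and $\Gamma$ lies in no hyperplane, $\Delta P\equiv\beta$.

If $P$ were reducible, Lemma 2 would make $\Gamma$ three parallel hyperplanes, and $\Delta P$ would be nonconstant. So $P$ is irreducible over $\mathbb R$ and, being a cubic, over $\mathbb C$. Hence $P$ divides every entire function that vanishes on $\Gamma$. Write $P=P_3+P_2+P_1+P_0$ in homogeneous parts. Then $P_3$ is harmonic.

*Step 2: a first-order identity.* Put
$$w_L(x,\tau)=u(Lx,L^2\tau)-a(L^2\tau)=L^{-3}P(Lx)\,h_L(x,\tau).$$
The $w_L$ are holomorphic and locally uniformly bounded on $\mathbb C^N\times\{\operatorname{Re}\tau>0\}$. So are the $h_L$, by the one-variable division inequality
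$$|P_3(e)h_L(x,\tau)|\le\max_{|\zeta|=1}|w_L(x+\zeta e,\tau)|.$$
Let $h_L\to h$ along a sequence $L\to\infty$. By (4), $|h(0,\tau)|\asymp\tau^{-3/2}$. Fix $\tau>0$ with $\partial_\tau h(0,\tau)\ne0$.

The function $(\partial_\tau-\Delta)w_L$ is independent of $x$. Evaluating it at $x=y/L$ and multiplying by $L^3$ gives
$$P(y)\,(\partial_\tau-\Delta)h_L-2L\,\nabla P(y)\cdot\nabla h_L-\beta L^2h_L=\text{const}.$$
Expand $h_L$ to second order at $0$. Let $y\cdot Ay$ be the quadratic Taylor term of $h(\cdot,\tau)$, with $A$ symmetric, and let $\theta=(\partial_\tau-\Delta)h(0,\tau)$. Then $\theta P-(2\nabla P\cdot\nabla+\beta)(y\cdot Ay)$ is a limit of functions of the form $(2\nabla P\cdot\nabla+\beta)(b\cdot y)+\text{const}$. These form a finite-dimensional space, which is closed. So for some $Q=x\cdot Ax+b\cdot x$,
$$2\nabla Q\cdot\nabla P+\beta Q=\theta P+\text{const},\qquad\theta+2\operatorname{tr}A\neq0.$$

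Move the origin so that $Ab=0$, and put $X=4Ax\cdot\nabla$. Comparing degrees gives
$$XP_3=\theta P_3,\qquad(X-\theta)P_2+2\partial_bP_3=-\beta\,x\cdot Ax,\qquad(X-\theta)P_1+2\partial_bP_2=-\beta\,b\cdot x.\tag{5}$$

*Step 3: forbidden limits.* We claim that $\rho^{-l}P(\rho e+\rho^sy)$, with $s>0$, cannot converge as $\rho\to\infty$ to $p(y)+C$, where $C\ne0$ and $p\neq0$ is harmonic and homogeneous of degree $d\ge2$.

The expression $\big(\prod(1+Rk_i)-1\big)\big(\prod(1-Rk_i)-1\big)$ is a rational function whose denominator is a power of $|\nabla P|^2$. By irreducibility it vanishes at all real regular points of $\{P=0\}$. After rescaling, $\{p=-C\}$ would therefore be minimal. This set is nonempty because $p$ changes sign. At its point nearest the origin, $\Delta p-p_{\nu\nu}=-d(d-1)p/|y|^2\neq0$, so it is not minimal. This proves the claim.

It follows that, for real $e$,
$$\nabla P_3(e)=0\ \Longrightarrow\ P_2(e)=0.\tag{6}$$
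Indeed, if $\partial_eP_3\not\equiv0$, then $\rho^{-2}P(\rho e+\rho^{1/2}y)\to\partial_eP_3(y)+P_2(e)$. If $\partial_eP_3\equiv0$, then $\rho^{-2}P(\rho e+\rho^{2/3}y)\to P_3(y)+P_2(e)$.

*Step 4: linear algebra.* By (5), $\mathcal L=\{e:\partial_eP_3\equiv0\}$ is $A$-invariant. Split each of $\mathcal L$ and $\mathcal L^\perp$ into eigenspaces $V$ of $A$. Let $\lambda_V$ be the eigenvalue and $\Delta_V$ the partial Laplacian.

Since $\Delta_VX=(X+8\lambda_V)\Delta_V$, the polynomial $\Delta_VP_3$ lies in the eigenspace of $X$ for $\theta-8\lambda_V$. It vanishes for $V\subset\mathcal L$. The remaining ones have distinct eigenvalues and sum to zero, so they all vanish. Applying $\Delta_V$ to the second equation of (5) gives
$$(8\lambda_V-\theta)\,\Delta_VP_2=-2\beta\lambda_V\dim V.$$

Suppose $\lambda_V\ne0$. Then $8\lambda_V\ne\theta$, and $P_2(e)\neq0$ for some $e\in V$. By (6), $\nabla P_3(e)\ne0$. Differentiating $XP_3=\theta P_3$ at $e$ shows that $\nabla P_3(e)$ is an eigenvector of $A$ with eigenvalue $\lambda'=\theta/4-2\lambda_V\neq0$.

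Now $\lambda'-\theta/12=-2(\lambda_V-\theta/12)$, and $A$ has finitely many eigenvalues. So every nonzero eigenvalue equals $\theta/12$. Since $\theta+2\operatorname{tr}A\ne0$, we get $\theta\neq0$.

Let $x_*$ be the orthogonal projection of $x$ on the range of $A$. The equations (5) now give, in turn,
$$P_3=P_3(x_*),\qquad P_2=\beta|x_*|^2/4,\qquad P_1=\beta\,b\cdot x/\theta.$$
From $\Delta P_2=\beta$ we get $\operatorname{rank}A=2$. Also $\rho^{-1}P(\rho b+\rho^{1/3}y)\to P_3(y)+\beta|b|^2/\theta$, so $b=0$ by Step 3.

Thus $P$ depends on two variables, and $\Gamma$ has at most one nonzero principal curvature. Since $c=1$, $\Gamma$ is flat. This contradicts the irreducibility of $P$. ∎

Propositions 4 and 5 and Lemma 2 prove Theorem A when $\operatorname{dist}(\cdot,\Gamma)$ is unbounded. Note that a quadric containing a round cylinder equals that cylinder.

## 4. Waves

Let $U=\cos(t\sqrt{-\Delta})f$. It is a smooth function of $x$ with values in the even tempered distributions of $t$, and
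$$u(x,t)=(4\pi t)^{-1/2}\int e^{-s^2/4t}U(x,s)\,ds.$$
Centred Gaussians span a dense subspace of the even Schwartz functions. So $a$ determines a distribution $m$ with $U(z,\cdot)=m$ for all $z\in\Gamma$.

We use three standard facts [H, §§8.2, 18.2, 25.2].

- If $(x,t;\xi,\tau)\in WF(U)$, then $|\tau|=|\xi|$ and $(x+t\xi/\tau,\xi)\in WF(f)$. This holds for any initial datum. Here $WF(f)$ is the conormal bundle of $M$.
- The wave front set of the restriction of a wave to $\Gamma\times\mathbb R$ consists of restrictions of covectors in its wave front set.
- The half-wave propagators are elliptic Fourier integral operators. They preserve nonvanishing of the principal symbol of a Lagrangian distribution.

**Lemma 6.** *Let $y\in M$, $s\ne0$ and $z=y+s\nu(y)\in\Gamma$. If $J_y(s)\neq0$, then $\nu(y)$ is not tangent to $\Gamma$ at $z$.*

*Proof.* Take $s>0$; for $s<0$ use $-\nu$. Suppose $\nu(y)$ is tangent. Let $\zeta$ be the restriction of the covector $(\nu(y),-1)$ to $\Gamma\times\mathbb R$ at $(z,s)$. Its spatial part has length one, so $(\nu(y),-1)$ is the only light-like covector restricting to $\zeta$.

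Write $U=U_1+U_2$, with data $\chi f$ and $(1-\chi)f$, where $\chi$ has small support and equals $1$ near $y$. Our covector traces back to $y$, so $\zeta\notin WF(U_2|_{\Gamma\times\mathbb R})$.

Since $J_y(s)\ne0$, the formula $d(y'+s'\nu(y'))=s'$, for $(y',s')$ near $(y,s)$, defines a smooth function near $z$, with $\nabla d(z)=\nu(y)$. Near $(z,s)$, and modulo smooth functions,
$$U_1=\int e^{i\lambda(d(x)-t)}A(x,t,\lambda)\,d\lambda,$$
where $A$ is an elliptic symbol of order $-1$. The restriction to $\Gamma\times\mathbb R$ has the same form, so its wave front set contains $\zeta$.

Hence $\zeta\in WF(U|_{\Gamma\times\mathbb R})$. This is impossible, because that restriction depends only on $t$. ∎

**Lemma 7.** *If $m$ has infinite singular support, then $\Gamma$ is a union of hyperplanes.*

*Proof.* Let $b>0$ be a singular point of $m$. Then every $z\in\Gamma$ has the form $y\pm b\nu(y)$ with $y\in M$.

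By the area formula, the critical values of these two maps are $\mathcal H^n$-null. The other values lie on countably many smooth hypersurfaces parallel to $M$. Two smooth hypersurfaces agree to second order at almost every point of their intersection.

So for almost every $z\in\Gamma$ there are $s=\pm b$ and $\epsilon=\pm1$ such that $y=z+s\nu(z)\in M$, $\nu(y)=\epsilon\nu(z)$, and
$$J_y(r)=p(s+\epsilon r)/p(s),\qquad\text{where }p(r)=\prod(1-rk_i(z)).$$
By (2), $p(s+\epsilon R)=c\,p(s)$ if $R>0$, and $\epsilon p'(s)=-Hp(s)$ if $R=0$.

Apply this to a countably infinite set of $b$. For almost every $z$, one such relation holds for infinitely many $s$, hence identically. This forces the polynomial $p$ to be constant. So $k=0$ almost everywhere. ∎

## 5. When $\operatorname{dist}(\cdot,\Gamma)$ is bounded

We assume this throughout the section. Given points $x_j$, write $K_j=K-x_j$, and similarly $M_j$, $\Gamma_j$, $f_j$. Along a subsequence, $K_j\to K_\infty$, $\Gamma_j\to\Gamma_\infty\ne\emptyset$, and $f_j\to g$ weakly-$*$. We call $g$ a *limit*. The real analytic set
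$$Z_g=\{x:\ G_t*g(x)=a(t)\text{ for all }t>0\}$$
contains $\Gamma_\infty$. Fix $t_0$ with $a'(t_0)\neq0$.

**Lemma 8.** *Every limit $g$ is a characteristic function, and $Z_g$ contains a piece of analytic hypersurface.*

*Proof.* At $z\in Z_g$, the Hessian of $G_{t_0}*g$ has nonzero trace. Choose $N$ independent directions in which the second derivative is nonzero. In a small ball $B$ about $z$, and for large $j$, each line in one of these directions meets $\Gamma_j$ at most twice. So $\mathcal H^n(\Gamma_j\cap B)$ is at most a constant times the sum of the measures of the $N$ projections of $\Gamma_j\cap B$.

Thus the areas of $\Gamma_j$ are locally bounded, and they tend locally to zero if $\mathcal H^n(Z_g)=0$. By (2), the same holds for $M_j$. Compactness in $BV$ gives the first assertion.

If $\mathcal H^n(Z_g)=0$, then $g$ is constant, which is impossible because $a$ is not. The second assertion now follows by stratifying $Z_g$. ∎

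**Lemma 9.** *If some $Z_g$ contains a hyperplane, then $\Gamma$ is a union of hyperplanes.*

*Proof.* Let the hyperplane be $\{x_N=0\}$, and let $g_e$ be the part of $g$ that is even in $x_N$. The Cauchy data of $G_t*g_e$ on the hyperplane are $(a(t),0)$. By the heat equation and analyticity, $g_e$ depends only on $x_N$. D'Alembert's formula gives $m(t)=g_e(t)\in\{0,\frac12,1\}$.

Suppose $m$ has finite singular support. Then $m$ is a step function, so $a$ is a nonconstant convergent power series in $t^{-1/2}$. Hence $|a'(t)|\gtrsim t^{-d/2}$ for some $d$ and all large $t$. By Lemma 1, $\Gamma$ lies in the zero set of a nonzero polynomial. Such a set misses arbitrarily large balls, a contradiction. So Lemma 7 applies. ∎

The next lemma takes the place of a curvature bound.

**Lemma 10.** *Let $W\subset Z_g$ be an embedded analytic hypersurface diffeomorphic to a ball. Along a subsequence, every compact subdomain of $W$ is a $C^\infty$ limit of pieces of $\Gamma_j$.*

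*Proof for $R=0$.* First, $\Gamma$ has bounded curvature. Otherwise the usual point selection gives $z_j\in\Gamma$ and $r_j\to0$ such that $(\Gamma-z_j)/r_j$ converges, as a pointed immersion, to a complete nonflat minimal hypersurface. The quadratic Taylor polynomial of $u(z_j+r_jx,t_0)-a(t_0)$ has norm $\gtrsim r_j^2$, and the remainder is $O(r_j^3)$. So the limit lies in a quadric, contradicting Lemma 2.

Off $\Gamma_\infty$, $g$ is locally $0$ or $1$, whereas $a(0+)=\frac12$. So $Z_g=\Gamma_\infty$. Near a generic $z\in W$ we have $Z_g=W$. Take $z_j\in\Gamma_j$ with $z_j\to z$.

By the curvature bound and Schauder estimates, $(\Gamma_j,z_j)$ subconverges smoothly to a complete analytic immersed hypersurface in $Z_g$. It agrees with $W$ near $z$. By analytic continuation it contains $W$.

*Proof for $R>0$.* Let $S=\operatorname{supp}g\subset K_\infty$. By (1), $\operatorname{dist}(z,S)=R$ for all $z\in W$.

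*Step 1. Each $z\in W$ has a unit normal $\nu$ with $z-R\nu\in S$ and $I+Rk>0$, where $k$ is the shape operator of $W$ for $\nu$.*

A point $y\in S$ nearest to $z$ must be of the form $z-R\nu$, with $I+Rk\ge0$. There are at most two such points. Suppose that for each of them $I+Rk$ has a unit null vector $v$.

Let $x=y+\xi\in S$ be near $y$, with $|x-z|^2\le R^2+h$. Then $\xi=o(1)$ as $h\to0$. The distance from $x$ to the point of $W$ over a small tangent vector $\eta$ is at least $R$. This gives
$$2\xi\cdot\eta\le h+\eta\cdot(I+Rk)\eta+O(|\xi||\eta|^2+|\eta|^3).$$
Taking $|\eta|=\sqrt h$ shows that the tangential part of $\xi$ is $O(\sqrt h)$. Taking $\eta=\pm\Lambda\sqrt h\,v$, with $\Lambda$ arbitrarily large, shows that $\xi\cdot v=o(\sqrt h)$.

Also $x$ lies in a spherical shell of thickness $O(h)$. So $|S\cap B(z,\sqrt{R^2+h})|=o(h^{1+n/2})$. This yields $a(t)=o(\sqrt t\,e^{-R^2/4t})$, contradicting (1).

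*Step 2. $W\subset\Gamma_\infty$.*

By Baire's theorem, every nonempty open subset of $W$ contains an open piece $W'$ on which Step 1 holds with a continuous $\nu$. Then $T'=\{z-R\nu:z\in W'\}$ is locally a smooth hypersurface in $\partial S$.

Each $y\in T'$ is a limit of points of $M_j$. So $y\in\partial B(z',R)$ for some $z'\in\Gamma_\infty$, and this ball misses $S$. Hence $z'=y\pm R\nu$. If the minus sign occurred densely in an open part of $T'$, then $S$ would locally equal the null set $T'$, which is impossible. So $\Gamma_\infty$ contains a dense subset of $W$, and hence all of $W$.

In particular, $K_\infty$ misses $B(z,R)$ for every $z\in W$.

*Step 3. Smooth convergence.*

Fix one $W'$, extend $\nu$ to $W$, and put $T=\{z-R\nu:z\in W\}$. Consider a small smooth piece of $T$ that is contained in $K_\infty$.

If $y_j\in M_j$ tends to a point of this piece, the exterior balls $B(y_j+R\nu(y_j),R)$ subconverge to a ball missing the piece. So $\nu(y_j)$ tends, up to sign, to the normal of $T$. In a thin neighbourhood of the piece, $M_j$ therefore consists, for large $j$, of graphs of small slope. By Step 2, $K_\infty$ has no points immediately above the piece. Hence the uppermost graph converges uniformly to it and has $K_j$ on its lower side.

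This applies to $T'$. By comparison with touching test surfaces, $T'$ satisfies (2). Analyticity then gives $\det(I+Rk)=1/c$ on all of $W$. So $I+Rk>0$ on $W$, and $T$ is everywhere a smooth immersed solution of (2).

The set $\{z\in W:z-R\nu\in K_\infty\}$ is closed and nonempty, and it is open by Lemma 3. So $T\subset K_\infty$, and the uppermost graphs converge locally uniformly along all of $T$.

We now use Savin's theorem [Sav, Theorem 1.1]. Suppose $F(D^2v,Dv,v,x)$ is degenerate elliptic, vanishes at $v=0$, and is smooth and uniformly elliptic near $v=0$. Then solutions with sufficiently small sup norm are small in $C^{2,\alpha}$ in the interior.

Apply it to the difference of the two graphs. The operator is $c-\prod(1-R\kappa_i)$, with the product replaced by zero when a factor is negative. With Schauder estimates this gives $C^\infty$ convergence. The parallel pieces of $\Gamma_j$ then converge smoothly to $W$. ∎

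**Lemma 11.** *Let $W_0\subset Z_g$ be a small analytic hypersurface whose Gauss map has constant rank, with image a submanifold $\Sigma\subset S^n$. Let $e\in\Sigma$ and $r,\varepsilon>0$.*

*(a) There is a hypersurface $W\subset Z_g$ as in Lemma 10 that contains a closed ball of radius $r$ in an affine space parallel to $(\mathbb Re\oplus T_e\Sigma)^\perp$. Its normal along this ball is $e$.*

*(b) There is a fixed ball of radius $r/4$ in $\mathbb R^N$ that carries, for infinitely many $j$, a smooth vector field within $\varepsilon$ of $e$ and nowhere tangent to $\Gamma_j$.*

*Proof.* (a) On $W_0$ we have $y\cdot\nu(y)=\gamma(\nu(y))$ for an analytic function $\gamma$ on $\Sigma$. Put
$$F_x(\sigma)=x\cdot\sigma-\gamma(\sigma),\qquad E_\sigma=\{y:F_y(\sigma)=0,\ dF_y(\sigma)=0\}.$$
The affine space $E_\sigma$ is parallel to $(\mathbb R\sigma\oplus T_\sigma\Sigma)^\perp$. It contains the Gauss fibre over $\sigma$, which has the same dimension. Since $Z_g$ is cut out by entire functions, $E_\sigma\subset Z_g$.

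Consider the map $(\sigma,y)\mapsto y$ on the $n$-manifold $\{(\sigma,y):y\in E_\sigma\}$. It is an immersion, with normal $\sigma$, exactly where $\det\operatorname{Hess}F_y(\sigma)\ne0$. On $E_e$ this determinant is a polynomial in $y$, and it is nonzero on the Gauss fibre. So it has no zeros on some closed ball of radius $r$ in $E_e$, with centre $y_0$ say. The image of a thin neighbourhood of this ball is the required $W$.

(b) Let $x=y_0+se+\xi$, with $|\xi|\le r/2$ and $s$ large. The function $F_x/s$ is $O(1/s)$-close to $\sigma\mapsto e\cdot\sigma$, which has a nondegenerate maximum at $e$. So $F_x$ has a critical point $\sigma(x)=e+O(1/s)$, smooth in $x$. Then
$$y(x)=x-F_x(\sigma(x))\,\sigma(x)\in E_{\sigma(x)}.$$

Let $\Pi_\sigma$ be the orthogonal projection on the direction space of $E_\sigma$. Since $\Pi_\sigma e=O(|\sigma-e|^2)$, we get $y(x)=y_0+\Pi_e\xi+O(1/s)$. So $y(x)\in W$. Fix a large $s$. Then the normal map of $W$ has a smooth inverse branch on $B(y_0+se,r/2)$.

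By Lemma 10, the same holds for the approximating pieces of $\Gamma_j$, on the concentric ball of radius $r/4$. Their normal lines are normal lines of $M_j$. Along this branch they have no focal points, and their parameter measured from $M_j$ is nonzero. By Lemma 6, their direction field is nowhere tangent to $\Gamma_j$. ∎

### End of the proof of Theorem A

Call a list of unit vectors $e_1,\dots,e_l$ *admissible* if the following holds for every $j$. Some ball $B(x_j,j)$ carries smooth vector fields $\sigma_1,\dots,\sigma_l$, each nowhere tangent to $\Gamma$, with $|\sigma_i-e_i|<1/j$. The empty list is admissible.

Choose a maximal linearly independent admissible list, with span $V$. Form a limit $g$ using its centres $x_j$. By Lemma 8 there is a $W_0$ as in Lemma 11.

By Lemma 11(b), any $e\in\Sigma$ can be appended to the list while keeping it admissible. Maximality gives $\Sigma\subset V$. Fix $e\in\Sigma$ and $r>0$. By Lemmas 11(a) and 10, pieces $W_j\subset\Gamma_j$ converge smoothly to a hypersurface containing
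$$\{y_0+\xi:\ \xi\in V^\perp,\ |\xi|\le r\},$$
with normal $e$ there.

Let $\Gamma'$ be the component of $\Gamma_j\cap B(0,j)$ containing $W_j$. It separates $B(0,j)$ into two domains $O^\pm$, labelled so that $e$ points into $O^+$ near $y_0$. After changing signs and passing to a subsequence, every $\sigma_i$ points into $O^+$ along $\Gamma'$. Then $e_i\cdot e\ge0$ for all $i$. Since $e\in V$, at least one of these inequalities is strict.

Let $t_i\in[r,2r]$ and $v=\sum t_ie_i$, so that $v\cdot e>0$. The field $\sum t_i\sigma_i$ converges uniformly to $v$. Its trajectory through $y_0+\xi\pm v$ therefore meets $W_j$ at time $\mp1+o(1)$. Its trajectories can cross $\Gamma'$ only from $O^-$ to $O^+$. Hence, for large $j$, all the points $y_0+\xi\pm v$ lie in $O^\pm$.

So each of $O^\pm$ contains a ball of radius $\delta r$ centred within $Cr$ of $y_0$, where $\delta$ and $C$ do not depend on $r$. Take $j$ large and expand these balls until they touch $\Gamma'$. At one contact point all $k_i\le1/(\delta r)$, and at the other all $k_i\ge-1/(\delta r)$. Letting $r\to\infty$ shows that (2) has flat type. Hyperplanes are therefore solutions of (2).

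For each $r$, take the ball on the side of $\Gamma'$ into which $\nu$ points, and translate its contact point to the origin. As $r\to\infty$, the closures of the opposite sides subconverge to a closed set $F$. This set contains $0$ and lies in a half-space with $0$ on its boundary.

By Lemma 3, $F$ contains the bounding hyperplane. The balls exhaust the complementary half-space, so this hyperplane lies in the limit of the translates of $\Gamma'$. It therefore lies in $Z_{g'}$ for some limit $g'$. By Lemma 9, $\Gamma$ is a union of hyperplanes. They are disjoint, hence parallel, and the same holds for $M$. ∎

## 6. Dimension three

*Proof of Theorem B.* The hypothesis implies that every coefficient in the short-time expansion of $u(y,t)$ is constant on $M$.

*The fifth coefficient.* Write $M$ as a graph $\varphi$ over its tangent plane, with complex coordinate $z$. Let $s=\sqrt{2t}$, let $\mathbf X$ be a standard planar Gaussian, and let $\Phi$ be the standard normal distribution function. After cutting off $\varphi$, we have $u(0,t)=\mathbb E\,\Phi(\varphi(s\mathbf X)/s)+O(t^\infty)$. The coefficient of $s^5$ is
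$$(2\pi)^{-1/2}\,\mathbb E\Big[\varphi_6-\tfrac16(\varphi^3)_8+\tfrac1{40}\varphi_2^5\Big],\tag{7}$$
where subscripts denote homogeneous parts.

The equation $\Delta\varphi=D^2\varphi(\nabla\varphi,\nabla\varphi)/(1+|\nabla\varphi|^2)$ determines the Taylor series of $\varphi$ polynomially from its terms $\operatorname{Re}(\alpha_lz^l)$, $l\ge2$. The coefficient $\alpha_l$ has weight $l-1$ under scaling and $l$ under rotation. The only rotation-invariant monomials of scaling weight five are $\alpha_2^2\bar\alpha_4$ and its conjugate.

So it suffices to compute (7) to third order in $h=\operatorname{Re}(\alpha_2z^2+\alpha_4z^4)$. Put $I=\operatorname{Re}(\alpha_2^2\bar\alpha_4)$.

The radial part of $D^2h(\nabla h,\nabla h)=8\operatorname{Re}(h_{\bar z}^2h_{zz})$ is $48I|z|^4$. So the radial part of $\varphi_6$ is $\frac43I|z|^6$. The radial part of $h^3$ is $\frac34I|z|^8$. Since $\mathbb E|\mathbf X|^6=48$ and $\mathbb E|\mathbf X|^8=384$, the expectation in (7) equals $64I-48I=16I$. Hence $I$ is constant on $M$.

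*Weierstrass coordinates.* Suppose $M$ is not planar. Near a nonumbilic point, choose a conformal coordinate $w=x+iy$ in which the second fundamental form is $\mathrm{II}=2\operatorname{Re}dw^2$. The metric is then $\rho^2|dw|^2$, where $\rho$ is a constant multiple of $(1+|G|^2)/|G'|$ and $G$ is the Gauss map.

Thus $\rho=|p|^2+|q|^2$, where $p,q$ are holomorphic with constant nonzero Wronskian. They satisfy $p''=Qp$ and $q''=Qq$ for one holomorphic function $Q$. In particular $\rho_{ww}=Q\rho$.

In graph coordinates, $\mathrm{II}_{zz}=\alpha_2$ and $\mathrm{II}_{zz;zz}=12\alpha_4$ at the origin. In the coordinate $w$, the Christoffel symbol is $2\rho_w/\rho$, so
$$\mathrm{II}_{ww}=1,\qquad\mathrm{II}_{ww;w}=-4\rho_w/\rho,\qquad\mathrm{II}_{ww;ww}=28\rho_w^2/\rho^2-4Q.$$
The scalar $\rho^{-8}\,\overline{\mathrm{II}_{ww}}^{\,2}\,\mathrm{II}_{ww;ww}$ equals $12\bar\alpha_2^2\alpha_4$. Therefore
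$$\operatorname{Re}(7\rho_w^2-Q\rho^2)=3I\rho^{10}.\tag{8}$$

*The rank argument.* Let $(\eta_1,\eta_2,\eta_3)=(p^2,\sqrt2\,pq,q^2)$, so that $\rho^2=\sum|\eta_i|^2$. Let $\mathcal T\eta=7\eta''-16Q\eta$. Then (8) reads
$$\sum_{i=1}^3\big(\mathcal T\eta_i\,\overline{\eta_i}+\eta_i\,\overline{\mathcal T\eta_i}\big)=12I\sum_{l=0}^{10}\binom{10}{l}|p^lq^{10-l}|^2 .$$
Treat $w$ and $\bar w$ as independent variables. The kernel on the left has rank at most $6$. The kernel on the right has rank $11$ unless $I=0$. So $I=0$. The identity now says that $\mathcal T$ preserves $\mathcal P=\operatorname{span}(\eta_i)$ and has a skew-Hermitian matrix in this basis.

The space $\mathcal P$ is the solution space of $\eta'''=4Q\eta'+2Q'\eta$. At any given point, choose $\eta\in\mathcal P$ with $\eta=\eta'=0$ and $\eta''=1$ there. Put $Y=\mathcal T\eta$, so that $Y'=12Q\eta'-2Q'\eta$. At that point $Y=7$, $Y'=0$ and $Y'''=22Q'$. Since $Y\in\mathcal P$, we get $22Q'=14Q'$. So $Q$ is constant.

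Then $1\in\mathcal P$ is an eigenvector of $\mathcal T$ with eigenvalue $-16Q$, so $\operatorname{Re}Q=0$. Equation (8) becomes $\rho_x^2=\rho_y^2$. Thus $\rho$ depends only on $x+y$ or only on $x-y$.

One family of asymptotic curves $x\mp y=\text{const}$ therefore consists of geodesics, and so of straight lines. By Catalan's theorem, a nonplanar ruled minimal surface is part of a helicoid. Analyticity extends this to all of $M$. ∎

*Proof of Corollary C.* If $a\not\equiv\frac12$, apply Theorem A. If $a\equiv\frac12$, the boundary is minimal by (1), and Theorem B applies.

The smooth connected boundary of a uniformly dense domain in $\mathbb R^3$ is a sphere, a circular cylinder or a minimal surface [MPS, Theorems 1.2–1.4]. Theorem B covers the last case.

Conversely, planes, spheres and cylinders are stationary isothermic by homogeneity. For the helicoid, the half-turn about the ruling through any given point fixes that point and exchanges the two sides, so $u=\frac12$ there. ∎
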